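\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Kab}{K^{\mathrm{ab}}}
\newcommand{\Kcyc}{K^{\mathrm{cyc}}}
\newcommand{\hh}{\hat h}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\theoremstyle{remark}
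\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Northcott's theorem over cyclotomic closures]{On Northcott's theorem for curves over cyclotomic and abelian closures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a curve over a number field $K$, and let $\Kcyc$ be the field obtained by adjoining all roots of unity to $K$. We show that $C$ has an infinite set of points of bounded height and of degree at most $d$ over $\Kcyc$ if, and only if, it has a map to $\PP^1$ of degree at most $d$ over $\Kcyc$. We also determine the answer over the maximal abelian extension of $K$, where torsion points of the Jacobian provide exactly one further source of points. The proof replaces a sequence of points by an arithmetic polarization, and then uses the Hodge index theorem to add up congruences at many primes. We give applications to Hilbert irreducibility and to isogenies of elliptic curves.
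\end{abstract}

\maketitle

\section{Introduction}

Northcott's theorem says that a curve over a number field $K$ has finitely many points of bounded height and bounded degree over $K$. If degrees are measured over the cyclotomic closure $\Kcyc$ then this fails for $\PP^1$, because of the roots of unity. We determine for which curves, and in which degrees, it remains true.

\subsection{Motivation}

The study of Northcott's theorem over infinite extensions was begun by Bombieri and Zannier in \cite{BZ}. They proved that abelian extensions of $K$ of finite exponent have finitely many elements of bounded height. No such statement can hold for $\Kcyc$, or for the maximal abelian extension $\Kab$, and the work on these fields has concentrated on points of very small height. One can still hope that the failure of finiteness is special to $\PP^1$, and that on any other curve it has a geometric explanation.

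Let $C$ be a smooth, projective, geometrically integral curve over $K$, and let $h$ be a Weil height attached to an ample divisor. For a field $K\subseteq F\subseteq\Qbar$, let $\gon_F(C)$ be the least degree of a nonconstant map $C\to\PP^1$ defined over $F$. We say that $C$ is \textbf{Northcott in degree $d$ over $F$} if
\[ \{P\in C(\Qbar) : [F(P):F]\leq d,\ h(P)\leq B\} \]
is finite for every $B$. If $F\supseteq \Kcyc$ and $\gon_F(C)\le d$, then pulling back roots of unity shows that $C$ does not have this property. The problem is to decide whether anything else can go wrong.

\subsection{Our results}

Over the cyclotomic closure there is no other obstruction.

\begin{customthm}{A}[Cyclotomic closure]\label{thmA}
The curve $C$ is Northcott in degree $d$ over $\Kcyc$ if, and only if, $\gon_{\Kcyc}(C)>d$.
\end{customthm}

This should be compared with the classical question, in which the ground field is a number field and the height is unrestricted.

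\begin{customthm}{a}[\cite{Frey}, Number fields]
Suppose that $C(K)\neq\emptyset$. If $C$ has infinitely many points of degree at most $d$ over $K$, then $\gon_K(C)\leq 2d$.
\end{customthm}

The factor $2$ is caused by abelian varieties inside the loci $W_e\subseteq \Pic^e(C)$ of effective divisor classes of degree $e$; see \cite{AH,DF}. These play no part in Theorem \ref{thmA}. Over $\Kab$ some of them return.

\begin{customthm}{B}[Abelian closure]\label{thmB}
Let $J$ be the Jacobian of $C$. The curve $C$ fails to be Northcott in degree $d$ over $\Kab$ if, and only if, one of the following holds:
\begin{enumerate}
\item[(i)] $\gon_{\Kab}(C)\leq d$;
\item[(ii)] for some $e\leq d$, the locus $W_e$ contains a translate $\xi+A'$, where $\xi\in \Pic^e(C)(\Kab)$ and $A'\subseteq J$ is an abelian subvariety over $\Kab$ with infinitely many $\Kab$-rational torsion points.
\end{enumerate}
In particular, $C$ is Northcott in degree $d$ over $\Kab$ when $\gon_{\Kab}(C)>2d$.
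\end{customthm}

By a theorem of Zarhin \cite{Zarhin}, case (ii) can only occur when $J$ has a factor with complex multiplication. Our last statement collects two applications.

\begin{customthm}{C}[Specializations and isogenies]\label{thmC}
Let $B$ be a real number.
\begin{enumerate}
\item[(i)] Let $f:C\to\PP^1$ be a nonconstant map over $\Kcyc$ with $\deg f<2\gon_{\Kcyc}(C)$. Then $f^{-1}(t)$ is irreducible over $\Kcyc$ for all but finitely many $t\in\Kcyc$ of height at most $B$.
\item[(ii)] Let $N>800d/7$. Consider the elliptic curves which are defined, together with a cyclic subgroup of order $N$, over some extension of $\Kcyc$ of degree at most $d$. Only finitely many of their $j$-invariants have height at most $B$. The same holds over $\Kab$ when $N>1600d/7$.
\end{enumerate}
\end{customthm}

Our proofs are not effective: they give no bound for the size of these finite sets.

\subsection{Small points in abelian extensions}

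The earlier results over $\Kcyc$ and $\Kab$ that are closest to ours concern points of height zero, or of height close to zero.

\begin{remark}
We recall the main ones.
\begin{itemize}
\item Ribet \cite{Ribet} proved that an abelian variety $A/K$ has finitely many torsion points over $\Kcyc$.
\item Amoroso and Dvornicich \cite{AD} proved that the nonzero Weil heights in $\QQ^{\mathrm{ab}}$ are bounded away from zero. Amoroso and Zannier \cite{AZ} extended this to $\Kab$, and to numbers of bounded degree over $\Kab$.
\item Baker and Silverman \cite{BS} proved that the canonical height is bounded below by a positive constant on the nontorsion points of $A(\Kab)$.
\item Dvornicich and Zannier \cite{DZ} proved irreducibility theorems over $\Kcyc$ for specializations at roots of unity. Theorem \ref{thmC}(i) applies to fewer maps, but allows every cyclotomic specialization of bounded height.
\end{itemize}
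\end{remark}

\subsection{From small height to bounded height}

The lower bounds above come from a congruence at a single prime, and one prime cannot compete with a large bound $B$. We instead show that each prime $p$ forces a contribution of order $(\log p)/p$, and that these contributions add up. Sums of local contributions appear in \cite{BZ} and \cite{BP}, where the local conditions concern one point of a curve. Our conditions relate different Galois conjugates of a point of $J$. They therefore live on a subvariety of a large power of $J$, and we have no control on the dimension or the degree of this subvariety.

To obtain an inequality that depends on neither, we use Ikoma's arithmetic version \cite{Ikoma} of the duality theorem of \cite{BDPP}. It lets us replace the points by a polarization. The principle that dense sequences of points and polarizations are interchangeable comes from the theory of globally valued fields of Ben Yaacov and Hrushovski; see \cite{Sz}. The local congruences are those of \cite{AD,AZ,BS}, and the use of the characteristic polynomial of Frobenius follows \cite{BS}.

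\tableofcontents

\section{Heights and local congruences}

In this section we fix our conventions, and record the congruences satisfied by abelian points in terms of functions on Berkovich spaces.

\subsection{Adelic line bundles}

A \emph{variety} is an integral projective $K$-scheme, and geometric intersection numbers are degrees over $K$. We use adelic line bundles in the sense of \cite{Zhang,YZ}, with rational coefficients and in additive notation. The height of a point $P$ is its arithmetic degree divided by $[K(P):K]$. Arithmetic intersection numbers of nef adelic line bundles are nonnegative.

Let $V$ be a normal variety of dimension $n$, and let $v$ be a place with $K_v=\QQ_p$, normalized by $|p|=1/p$. For a model function $\rho$ on the Berkovich space $V_v^{\mathrm{an}}$, let $\ov O(\rho)$ be the trivial bundle with $\|1\|=e^{-\rho}$ at $v$ and the trivial metric elsewhere. Then
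\begin{equation}\label{vertical}
\ov O(\rho)\cdot \ov L_1\cdots \ov L_n=\int \rho\; c_1(\ov L_1)\cdots c_1(\ov L_n),
\end{equation}
where the measure is that of Chambert-Loir \cite{CL}. It has total mass $L_1\cdots L_n$, and it is positive when the metrics are semipositive. If the metrics at $v$ come from line bundles $\mathcal L_i$ on a normal model with special fibre $\sum m_ZZ$, then
\begin{equation}\label{components}
c_1(\ov L_1)\cdots c_1(\ov L_n)=\sum_Z m_Z\,(\mathcal L_1\cdots\mathcal L_n\cdot Z)\,\delta_{\xi_Z},
\end{equation}
where $\xi_Z$ is the point that reduces to the generic point of $Z$.

\subsection{Admissible places}

Until the end of Section \ref{abeliansection}, $A$ is an abelian variety over $K$ of dimension $g\geq1$, and $\Gamma=\Gal(\Kab/K)$. Embed $A$ in $\PP^r$ by a symmetric very ample line bundle $M$, with the origin at $(1:0:\cdots:0)$. Let $\ov M$ be $M$ with its canonical metrics. It is nef, and its height is the canonical height $\hh$.

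\begin{definition}
A place $v$ of $K$ is \textbf{admissible} if $K_v=\QQ_p$ for an odd prime $p=p_v$, the closure of $A$ in $\PP^r_{\ZZ_p}$ is an abelian scheme $\mathcal A$, and the metric of $\ov M$ at $v$ is induced by $\mathcal O(1)$. We put $\omega_v=(\log p)/(p-1)$.
\end{definition}

All but finitely many places of degree one are admissible. Hence $\sum (\log p_v)/p_v$, taken over the admissible places, diverges.

For admissible $v$, let $\varphi_v\in\Gamma$ be a Frobenius element, and let $\pi_v$ be the Frobenius endomorphism of the special fibre of $\mathcal A$. Write $\Phi_v(X)=\sum_{j=0}^{2g}c_jX^j$ for the characteristic polynomial of $\pi_v$. Its roots have absolute value $\sqrt p$, and
\begin{equation}\label{weil}
c_0=p^g,\qquad |c_j|\leq \binom{2g}{j}p^{g-j/2}.
\end{equation}
Let $A_v\subseteq A(\Kab)$ be the set of points which, at every place above $v$, reduce to the origin modulo the ideal $\{a:|a|\le p^{-1/(p-1)}\}$. This is a $\Gamma$-stable subgroup.

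\begin{lemma}\label{congruence}
Let $L/K$ be a finite abelian extension and let $v$ be admissible.
\begin{enumerate}
\item[(i)] If $v$ is ramified in $L$, then its inertia group contains an element $\sigma\neq1$, of order at most $p$, such that $(\tau-1)A(L)\subseteq A_v$ for all $\tau\in\langle\sigma\rangle$.
\item[(ii)] If $v$ is unramified in $L$ and $P\in A(L)$, then $\varphi_vP\equiv\pi_vP$ modulo $p$ at every place above $v$. In particular $\Phi_v(\varphi_v)P\in A_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Gal(L/K)$ is abelian and permutes the places above $v$ transitively, so it is enough to work at one of them. Part (ii) is then the definition of $\varphi_v$, together with $\Phi_v(\pi_v)=0$.

For (i), the local Kronecker--Weber theorem embeds the completion of $L$ in some $\QQ_p(\zeta_m)$. Choose $m$ with the least possible power of $p$; then $p\mid m$. The group $\Gal(\QQ_p(\zeta_m)/\QQ_p(\zeta_{m/p}))$ is cyclic of order $p$ or $p-1$, and it acts nontrivially on $L$. Its elements multiply $\zeta_m$ by $p$-th roots of unity, so they act trivially on $\ZZ_p[\zeta_m]/(1-\zeta_p)$. Take $\sigma$ to be the restriction of a generator.
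\end{proof}

\subsection{Test functions}

For a morphism $y:V\to A$ we write $\ov M_y=y^*\ov M$. The two parts of Lemma \ref{congruence} lead to two types of functions.

\begin{definition}
Let $v$ be admissible, and let $y,y':V\to A$ be morphisms. At a point of $V_v^{\mathrm{an}}$, write $(X_i)$ and $(Y_i)$ for the coordinates of $y$ and $y'$, scaled to have maximal absolute value $1$. A \textbf{test function} $\rho$ at $v$, with \textbf{depth} $w$ and \textbf{bundle} $\ov N$, is one of the following.
\begin{itemize}
\item Type I, attached to $y$: here $w=\omega_v$, $\ov N=\ov M_y$, and
\[ \rho=\min\Big\{w,\,-\log\max_{i\geq1}|X_i|\Big\}. \]
\item Type II, attached to $(y,y')$: here $w=\log p$, $\ov N=p\ov M_y+\ov M_{y'}$, and
\[ \rho=\min\Big\{w,\,-\log\max_{i,j}|X_i^pY_j-X_j^pY_i|\Big\}. \]
\end{itemize}
A point $Q\in V(\Qbar)$ \textbf{saturates} $\rho$ if $\rho=w$ at all points of $V_v^{\mathrm{an}}$ above $Q$.
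\end{definition}

In both cases $0\le\rho\le w$, and $\ov N-\ov O(\rho)$ is semipositive. Indeed its metric at $v$ is, respectively,
\[ \frac{|s|}{\max\{e^{-w}|X_0|,|X_1|,\dots,|X_r|\}}\qquad\text{or}\qquad \frac{|s|}{\max_{i,j}\{|X_i^pY_j-X_j^pY_i|,\ |pX_i^pY_j|\}}. \]
A function of Type I is saturated by $Q$ when $y(Q)\in A_v$. By Lemma \ref{congruence}(ii), a function of Type II is saturated by $Q$ when $y(Q)\in A(\Kab)$ is unramified at $v$ and $y'(Q)=\varphi_v\,y(Q)$.

\section{From points to polarizations}

The goal of this section is to exchange a dense set of points for a single adelic line bundle. The line bundle remembers the heights of the points and their congruences. It also supplies a notion of degree, which the points do not have.

\subsection{Degrees, heights and measures}

Let $V$ be a normal variety of dimension $n\geq1$. A \textbf{polarization} of $V$ is a nef adelic line bundle $\ov H$ which is induced by a model and has $H$ ample.

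Let $(x_e)_{e\in I}$ be finitely many morphisms $V\to A$. By the theorem of the cube, $y\mapsto\ov M_y$ is quadratic on the group that they generate. We may therefore define a nef adelic line bundle $\ov M_u$ for every rational linear combination $u$ of the $x_e$. Put
\[ \Delta(u)=M_u\cdot H^{n-1},\qquad \eta(u)=\frac{\ov M_u\cdot\ov H^{\,n}}{H^n}, \]
and, at an admissible place that will be clear from context,
\[ \mu_u=c_1(\ov M_u)\,c_1(\ov H)^{n-1},\qquad \mu_H=\frac{c_1(\ov H)^n}{H^n}. \]
Then $\mu_H$ is a probability measure and $\mu_u$ has mass $\Delta(u)$. The functions $\Delta$ and $\eta$, and the function $u\mapsto\mu_u(T)$ for any Borel set $T$, are positive semidefinite quadratic forms. If a morphism $y$ has infinite image then $\Delta(y)>0$, because $H$ is ample.

\begin{lemma}\label{support}
If $\rho$ is of Type I and attached to $y$, then $\mu_y\{\rho>0\}=0$. If $\rho$ is of Type II and attached to $(y,y')$, then $\mu_{y'}=p\,\mu_y$ on the set $\{\rho>0\}$.
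\end{lemma}

\begin{proof}
Choose a normal model over $\ZZ_p$ that carries $\ov H$, and on which $y$ and $y'$ extend to morphisms to $\mathcal A$. Let $Z$ be a component of the special fibre with $\rho(\xi_Z)>0$. In the first case $y$ contracts $Z$ to the origin. In the second case $y'=\pi_v\circ y$ on $Z$, and $\pi_v^*\mathcal O(1)=\mathcal O(p)$. Now apply \eqref{components}.
\end{proof}

\subsection{Choosing the polarization}

A hermitian $\QQ$-line bundle, with continuous metric, is \emph{pseudo-effective} if its sum with every big one is big. We use the following result.

\begin{theorem}[{\cite[Theorem 6.4]{Ikoma}}]\label{ikoma}
Let $\mathcal Y$ be a normal projective arithmetic variety whose generic fibre has dimension $n$, and let $\ov{\mathcal D}$ be a hermitian $\QQ$-line bundle on $\mathcal Y$ that is not pseudo-effective. Then there are a projective birational morphism $\psi:\mathcal Y'\to\mathcal Y$, with $\mathcal Y'$ normal, and an ample hermitian $\QQ$-line bundle $\ov{\mathcal H}$ on $\mathcal Y'$ such that $\psi^*\ov{\mathcal D}\cdot\ov{\mathcal H}^{\,n}<0$.
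\end{theorem}

\begin{proposition}\label{duality}
Let $I$ be a finite set, and let $V_0\subseteq A^I$ be a variety of dimension $n\geq1$ with coordinate maps $x_e$. Let $\Sigma\subseteq V_0(\Qbar)$ be a Zariski dense set of points whose coordinates have canonical height at most $B$. Suppose that we are given:
\begin{itemize}
\item finitely many test functions $\rho_k$, of depths $w_k$, that are attached to integer combinations of the $x_e$ and are saturated by every point of $\Sigma$;
\item a group $G$ of permutations of $I$ that sends each point of $\Sigma$ to Galois conjugates of that point.
\end{itemize}
Then for every $\epsilon>0$ there are a normal variety $V$ with an action of $G$, an equivariant birational morphism $V\to V_0$, and a $G$-invariant polarization of $V$ such that
\begin{equation}\label{dual}
\sum_{e\in I}\eta(x_e)\leq (B+1)|I|\qquad\text{and}\qquad \int(w_k-\rho_k)\,d\mu_H\leq\epsilon w_k\quad\text{for all }k.
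\end{equation}
\end{proposition}

\begin{proof}
The variety $V_0$ is $G$-stable, since it is the closure of a set of closed points fixed by $G$. Replace it by its normalization, and keep only the points of $\Sigma$ in the normal locus. Choose rational numbers $t_k\geq (B+1)|I|/(\epsilon w_k)$, and put
\[ \ov D=\sum_e\ov M_{x_e}+\sum_k t_k\,\ov O(w_k-\rho_k). \]
The height of $\ov D$ is at most $B|I|$ on $\Sigma$.

Approximate the metrics of $\ov D$ by model metrics, with total error at most $1/4$. Then rescale an archimedean metric so that all heights decrease by $B|I|+1/2$. This gives a hermitian $\QQ$-line bundle $\ov{\mathcal D}$ on a normal model $\mathcal V_0$, of height at most $-1/4$ on $\Sigma$. After passing to a model that dominates all translates of $\mathcal V_0$, we may assume that $G$ acts on $\mathcal V_0$.

The bundle $\sum_{\tau\in G}\tau^*\ov{\mathcal D}$ is the pullback of a hermitian bundle $\ov{\mathcal D}'$ on $\mathcal Y=\mathcal V_0/G$. Heights are Galois invariant, so $\ov{\mathcal D}'$ has height at most $-1/4$ on the image of $\Sigma$.

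We claim that $\ov{\mathcal D}'$ is not pseudo-effective. Let $\ov{\mathcal L}$ be ample on $\mathcal Y$. Its height is bounded on the image of $\Sigma$, because $\sum M_{x_e}$ is ample. For small rational $\delta>0$, the bundle $\ov{\mathcal D}'+\delta\ov{\mathcal L}$ therefore has negative height on a dense set. So no multiple of it has a nonzero section of supremum norm at most $1$, and it is not big.

Take $\mathcal Y'$ and $\ov{\mathcal H}$ from Theorem \ref{ikoma}. Let $V$ be the generic fibre of the normalization of $\mathcal Y'$ in the function field of $V_0$, and let $\ov H$ be the pullback of $\ov{\mathcal H}$. This is a $G$-invariant polarization. The projection formula and invariance give $\ov{\mathcal D}\cdot\ov H^{\,n}<0$. Undoing the rescaling and the approximation, and using \eqref{vertical}, we find
\[ \sum_e\eta(x_e)+\sum_k t_k\int(w_k-\rho_k)\,d\mu_H<B|I|+\tfrac34. \]
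Every term on the left is nonnegative, and \eqref{dual} follows.
\end{proof}

\section{Adding up local contributions}

We keep the notation of the previous section. Call a test function \textbf{$\epsilon$-saturated} if $\int(w-\rho)\,d\mu_H\le\epsilon w$. We show that $\eta(u)$ must be large if, at many places, $\mu_u$ has substantial mass where such a function vanishes. The input is the arithmetic Hodge index theorem.

\begin{theorem}[\cite{YZ}]\label{hodge}
Let $\ov H$ be a nef adelic line bundle on a normal variety of dimension $n\ge1$, with $H$ big. If $\ov E$ is an integrable adelic line bundle with $E\cdot H^{n-1}=0$, then $\ov E^{\,2}\cdot\ov H^{\,n-1}\leq0$.
\end{theorem}

If the variety is not geometrically connected, one applies \cite{YZ} over its field of constants.

\begin{proposition}\label{energy}
Let $S$ be a finite set of admissible places. For each $v\in S$, let $\rho_v$ be an $\epsilon$-saturated test function at $v$, with depth $w_v$ and bundle $\ov N_v$, and assume that $d_v=N_v\cdot H^{n-1}$ is positive. If $\Delta(u)>0$, then
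\[ \sum_{v\in S}w_v\,\frac{\Delta(u)}{d_v}\,(\theta_v-\epsilon)_+^2\leq2\eta(u),\qquad\text{where }\ \theta_v=\frac{\mu_u\{\rho_v=0\}}{\Delta(u)}. \]
\end{proposition}

\begin{proof}
By Theorem \ref{hodge}, the pairing $\langle\ov E,\ov E'\rangle=-\ov E\cdot\ov E'\cdot\ov H^{\,n-1}$ is positive semidefinite on the bundles with $E\cdot H^{n-1}=0$. We apply it to
\[ \ov E=\ov M_u-t\ov H,\quad\text{with } t=\frac{\Delta(u)}{H^n},\qquad\text{and}\qquad \ov E_v=\ov O(w_v-\rho_v). \]
Since $\ov M_u$ and $\ov H$ are nef,
\[ \langle\ov E,\ov E\rangle=2t\,\ov M_u\cdot\ov H^{\,n}-\ov M_u^{\,2}\cdot\ov H^{\,n-1}-t^2\,\ov H^{\,n+1}\leq2\Delta(u)\eta(u). \]
The $\ov E_v$ are pairwise orthogonal, as they are supported at different places. The constant $w_v$ does not affect the norm of $\ov E_v$, so by \eqref{vertical} and semipositivity
\[ \langle\ov E_v,\ov E_v\rangle=\int\rho_v\,\Big(c_1\big(\ov N_v-\ov O(\rho_v)\big)-c_1(\ov N_v)\Big)c_1(\ov H)^{n-1}\leq w_vd_v. \]
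Finally,
\[ -\langle\ov E,\ov E_v\rangle=\int(w_v-\rho_v)\,d\mu_u-\Delta(u)\int(w_v-\rho_v)\,d\mu_H\geq w_v\Delta(u)(\theta_v-\epsilon). \]
Bessel's inequality gives $\sum_v\langle\ov E,\ov E_v\rangle^2/(w_vd_v)\leq\langle\ov E,\ov E\rangle$, and the proposition follows.
\end{proof}

A single place already has a useful consequence. It transfers a lower bound for the height from a morphism to any rational combination that is close to it in degree.

\begin{lemma}\label{compare}
Let $y$ be an integer combination of the $x_e$ with $\Delta(y)>0$. Suppose that the Type I function attached to $y$ at an admissible place $v_0$ is $\frac29$-saturated. If $\Delta(y-u)\leq\Delta(y)/16$, then $\eta(u)\geq\omega_{v_0}/8$.
\end{lemma}

\begin{proof}
Let $T=\{\rho>0\}$. By Lemma \ref{support}, $y$ is a null vector of the positive semidefinite form $u\mapsto\mu_u(T)$. Hence $\mu_u(T)=\mu_{u-y}(T)\leq\Delta(y)/16$. The triangle inequality gives $\Delta(u)\geq\frac9{16}\Delta(y)$, and so $\theta_{v_0}\geq\frac89$. Proposition \ref{energy} now gives
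\[ 2\eta(u)\geq\omega_{v_0}\cdot\tfrac9{16}\cdot\left(\tfrac23\right)^2=\tfrac14\omega_{v_0}.\qedhere \]
\end{proof}

\section{Abelian points of bounded height}\label{abeliansection}

This section is devoted to the following statement, which we will apply to the Jacobian of $C$.

\begin{proposition}\label{finite}
For every $B$, the points of $A(\Kab)$ with $\hh\leq B$ lie in finitely many classes modulo torsion.
\end{proposition}

We first sort the places according to their behaviour along a sequence of points. We then treat the ramified and the unramified places separately.

\subsection{Sorting the places}

Fix admissible places $v_1,v_2$ of different residue characteristics, and put
\[ \Theta=\Phi_{v_1}(\varphi_{v_1})\,\Phi_{v_2}(\varphi_{v_2})\in\ZZ[\Gamma],\qquad\Lambda=\Theta\cdot A(\Kab). \]
The operator $\Phi_v(\varphi_v)$ kills all torsion of order prime to $p_v$, so $\Theta$ kills all torsion. Also, $\Phi_v(\varphi_v)$ is injective on $A(\Kab)\otimes\QQ$, because $\varphi_v$ has finite orbits and no root of $\Phi_v$ is a root of unity. It follows that $\Lambda$ is a torsion-free $\Gamma$-module, and that $\Theta$ identifies it with $A(\Kab)$ modulo torsion. A fixed element of $\ZZ[\Gamma]$ multiplies canonical heights by at most a constant.

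Let $(P_i)$ be a sequence of distinct points of $\Lambda$ with $\hh(P_i)\le B$. When an admissible place $v$ ramifies in $K(P_i)$, choose $\sigma_{v,i}\in\Gal(K(P_i)/K)$ as in Lemma \ref{congruence}(i). After passing to a diagonal subsequence, each admissible $v$ satisfies one of the following conditions for all $i$ that are large in terms of $v$.
\begin{itemize}
\item[(U)] The place $v$ is unramified in $K(P_i)$.
\item[(R)] It is ramified, the order $e_v$ of $\sigma_{v,i}$ is independent of $i$, and the points $(\sigma_{v,i}-1)P_i$ are pairwise distinct.
\item[(C)] It is ramified, and $(\sigma_{v,i}-1)P_i$ is a point $R_v$ independent of $i$.
\end{itemize}
We call such a sequence \textbf{sorted}.

\begin{lemma}\label{typeC}
A sorted sequence has only finitely many places of type \textup{(C)}.
\end{lemma}

\begin{proof}
Each $R_v$ is a nonzero element of $\Lambda$, so it is not torsion. By \cite[Theorem 0.1]{BS} there is $c>0$ with $\hh(R_v)\geq c$ for all $v$.

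Suppose that there are infinitely many such places. For any $m$ we can then choose $m$ of them, in order, so that each is unramified in the fields of definition of the earlier points $R_v$. Write $R_k=(\sigma_k-1)P$ for the corresponding points, where $P=P_i$ with $i$ large. For $j<k$, the element $\sigma_k$ fixes $R_j$. The height pairing is Galois invariant, so
\[ \langle R_j,R_k\rangle=\langle(\sigma_k^{-1}-1)R_j,P\rangle=0\qquad\text{and}\qquad\langle P,R_k\rangle=-\tfrac12\hh(R_k). \]
Bessel's inequality gives $B\geq\frac14\sum_k\hh(R_k)\geq mc/4$, which is false for large $m$.
\end{proof}

In the next two subsections, $(P_i)$ is a sorted sequence that lies in $\Lambda\cap A_{v_0}$ for a fixed admissible place $v_0$. Every $\ZZ[\Gamma]$-multiple of $P_i$ then lies in $A_{v_0}$ as well. We put $B_1=B+1$.

\subsection{The ramified places}

\begin{lemma}\label{typeR}
The sum of $\omega_v$ over the places of type \textup{(R)} converges.
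\end{lemma}

\begin{proof}
Let $S$ be a finite nonempty set of places of type (R), and put $W=\sum_{v\in S}\omega_v$. We will bound $W$ independently of $S$.

Let $G=\prod_{v\in S}\ZZ/e_v\ZZ$, written multiplicatively with generators $\sigma_v$. For large $i$ it acts on $K(P_i)$ through $\sigma_v\mapsto\sigma_{v,i}$. Consider the points $(\tau P_i)_{\tau\in G}$ of $A^G$. Let $V_0$ be a component of positive dimension of their Zariski closure over $K$, and let $\Sigma$ consist of the points on it. Translation by $G$ on the index set sends each of these points to Galois conjugates.

We identify $a=\sum a_\tau\tau\in\QQ[G]$ with the combination $\sum a_\tau x_\tau$, and we put $a_v=\sigma_v-1$. The points of $\Sigma$ saturate the following functions of Type I:
\begin{itemize}
\item at $v_0$, those attached to $a_{v'}$ for $v'\in S$;
\item at $v\in S$, those attached to $(\tau-1)a_{v'}$ for $\tau\in\langle\sigma_v\rangle$ and $v'\in S$.
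\end{itemize}
Apply Proposition \ref{duality} to these functions, with $\epsilon=\min\{2/9,1/W\}$. The resulting forms $\Delta$ and $\eta$ are $G$-invariant. There are therefore numbers $\delta_\chi,\nu_\chi\geq0$, indexed by the characters of $G$, such that
\[ \Delta(a)=\sum_\chi\delta_\chi|\chi(a)|^2,\qquad\eta(a)=\sum_\chi\nu_\chi|\chi(a)|^2,\qquad\sum_\chi\nu_\chi=\eta(1)\leq B_1. \]
By condition (R), each $a_v$ has infinite image, and so $\Delta(a_v)>0$. Define the weight of a character by
\[ W(\chi)=\sum_{v\in S,\ \chi(\sigma_v)\neq1}\omega_v. \]

\emph{Step 1: the degree is carried by characters of bounded weight.} Fix $a=a_{v'}$ with $v'\in S$. For $v\in S$ put
\[ r_v=\frac1{\Delta(a)}\sum_{\chi(\sigma_v)\neq1}\delta_\chi|\chi(a)|^2, \]
and suppose that $r_v>0$. The average of $\Delta((\tau-1)a)$ over $\tau\in\langle\sigma_v\rangle$ is $2r_v\Delta(a)$. So we may choose $\tau$ such that $y=(\tau-1)a$ satisfies
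\[ s:=\Delta(y)/\Delta(a)\geq2r_v. \]
Let $\rho$ be the Type I function attached to $y$ at $v$. By Lemma \ref{support} and the inequality $\mu_y\le2\mu_a+2\mu_{\tau a}$,
\[ \mu_a\{\rho=0\}+\mu_{\tau a}\{\rho=0\}\geq\tfrac12\Delta(y). \]
Since $\ov H$ is invariant, the second term is what the first term becomes when $\tau$ is replaced by $\tau^{-1}$. This replacement does not change $s$, so we may assume that $\mu_a\{\rho=0\}\geq\Delta(y)/4$.

In Proposition \ref{energy} with $u=a$, the place $v$ then contributes at least
\[ \frac{\omega_v}{s}\Big(\frac s4-\epsilon\Big)_+^2\geq\omega_v\Big(\frac s{16}-\frac\epsilon2\Big)\geq\omega_v\Big(\frac{r_v}8-\frac\epsilon2\Big). \]
Sum over the places with $r_v>0$, and use $\epsilon W\leq1$ and $\eta(a)\leq4B_1$. We obtain
\begin{equation}\label{light}
\frac1{\Delta(a)}\sum_\chi W(\chi)\,\delta_\chi|\chi(a)|^2=\sum_{v\in S}\omega_vr_v\leq16\eta(a)+4\leq64B_1+4.
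\end{equation}

\emph{Step 2: these characters carry a definite part of the height.} Put $W_0=16(64B_1+4)$ and $\Omega=\{\chi:W(\chi)\leq W_0\}$. The set $\Omega$ is stable under Galois conjugation, so its idempotent $e_\Omega$ lies in $\QQ[G]$. By \eqref{light} and Markov's inequality, $\Delta(a_v-e_\Omega a_v)\leq\Delta(a_v)/16$ for every $v\in S$. Lemma \ref{compare} gives
\[ \frac{\omega_{v_0}}8\leq\eta(e_\Omega a_v)\leq4\sum_{\chi\in\Omega,\ \chi(\sigma_v)\neq1}\nu_\chi. \]
Multiply by $\omega_v$ and sum over $v\in S$. This yields
\[ \frac{\omega_{v_0}}{32}\,W\leq\sum_{\chi\in\Omega}W(\chi)\nu_\chi\leq W_0B_1, \]
which is the required bound.
\end{proof}

\subsection{The unramified places}

The orders of the Frobenius elements need not stay bounded along the sequence, so we can no longer arrange that $\Delta$ is invariant. We will show instead that, for some $v$, the relation $\Phi_v(\varphi_v)=0$ holds approximately with respect to $\Delta$. This will contradict Lemma \ref{compare}.

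\begin{lemma}\label{typeU}
The sum of $(\log p_v)/p_v$ over the places of type \textup{(U)} converges.
\end{lemma}

\begin{proof}
Suppose not. Then there is a finite set $S$ of places of type (U) for which both
\[ W=\sum_{v\in S}\frac{\log p_v}{p_v}\qquad\text{and}\qquad\min_{v\in S}p_v \]
are as large as we please in terms of $g$, $B_1$ and $v_0$. In this proof, implied constants depend only on $g$.

Let $I=\{0,1,\dots,2g\}^S$, and put $\varphi^e=\prod_v\varphi_v^{e(v)}$ for $e\in I$. Define $V_0$ and $\Sigma$ as before, starting from the points $(\varphi^eP_i)_{e\in I}$. An \emph{edge in direction $v$} is a pair $(x_e,x_{e'})$, where $e'$ is obtained from $e$ by adding $1$ to the coordinate $e(v)$.

Apply Proposition \ref{duality} with the trivial group, with $\epsilon=\min\{2/9,1/W\}$, and with the following test functions:
\begin{itemize}
\item at $v_0$, the Type I functions attached to the $x_e$;
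\item at $v\in S$, the Type II functions attached to the edges in direction $v$.
\end{itemize}
Since the $P_i$ are distinct, $\Delta(x_e)>0$ for all $e$.

\emph{Step 1: little mass lies off the graphs of Frobenius.} For an edge $(y,y')$ in direction $v$, with test function $\rho$, put
\[ \alpha=\frac{\mu_y\{\rho=0\}}{\Delta(y)},\qquad\beta=\frac{\mu_{y'}\{\rho=0\}}{\Delta(y')},\qquad\lambda=\frac{\Delta(y')}{p\,\Delta(y)},\qquad\gamma=\frac{\alpha+\lambda\beta}{1+\lambda}. \]
Thus $\gamma$ is the proportion of the measure $p\mu_y+\mu_{y'}$ that lies on $\{\rho=0\}$.

Apply Proposition \ref{energy} twice to each $x_e$, once with the edges that start at $x_e$ and once with the edges that end there. The total contribution of the edge $(y,y')$ is
\[ \frac{\log p}{p}\cdot\frac{(\alpha-\epsilon)_+^2}{1+\lambda}+\log p\cdot\frac{\lambda(\beta-\epsilon)_+^2}{1+\lambda}\geq\frac{\log p}{p}\,(\gamma^2-2\epsilon), \]
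by convexity. There are fewer than $|I|$ edges in each direction, so \eqref{dual} gives
\[ \sum_{v\in S}\frac{\log p_v}{p_v}\sum_{\text{edges in direction }v}\gamma^2\leq(4B_1+2)|I|. \]
Fix a place $v$ for which the inner sum is at most $(4B_1+2)|I|/W$, and write $p=p_v$. The lines in direction $v$ partition $I$. By Markov's inequality, applied to this sum and to \eqref{dual}, there is a line $y_0,\dots,y_{2g}$ such that
\begin{equation}\label{line}
\sum_j\eta(y_j)\ll B_1,\qquad\text{and each of its edges has }\gamma\leq\gamma_0\ll\sqrt{B_1/W}.
\end{equation}

\emph{Step 2: an approximate linear relation.} At the place $v$, put $m_j=p^{-j}\mu_{y_j}$, and write $\|\cdot\|$ for total variation. Let $T_j$ be the set where the test function of $(y_j,y_{j+1})$ is positive. By Lemma \ref{support}, $m_j=m_{j+1}$ on $T_j$. Hence
\[ \|m_{j+1}-m_j\|\leq(m_j+m_{j+1})(T_j^c)\leq\gamma_0\big(\|m_j\|+\|m_{j+1}\|\big). \]
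We may assume that $\gamma_0\leq1/3$. Then $\|m_j\|\leq2^j\Delta(y_0)$, and so $\|m_j-m_k\|\ll\gamma_0\Delta(y_0)$ for all $j$ and $k$. With $T=\bigcap_jT_j$, it follows that
\[ m_k(T^c)\ll\gamma_0\Delta(y_0)\qquad\text{for }0\leq k\leq 2g. \]

Now put $z=\sum_jc_jy_j$, where the $c_j$ are the coefficients of $\Phi_v$. At a point of $T$, the reduction of $y_j$ is the image under $\pi_v^j$ of the reduction of $y_0$. So $z$ reduces to the origin there, and $\mu_z(T)=0$ by Lemma \ref{support}. The Cauchy--Schwarz inequality and \eqref{weil} give
\[ \Delta(z)=\mu_z(T^c)\ll\sum_jc_j^2\,p^j\,m_j(T^c)\ll\gamma_0\,p^{2g}\Delta(y_0). \]

\emph{Step 3: the contradiction.} Let
\[ u=y_0-p^{-g}z=-\sum_{j\geq1}p^{-g}c_jy_j. \]
If $W$ is large enough then $\Delta(y_0-u)\leq\Delta(y_0)/16$, and Lemma \ref{compare} gives $\eta(u)\geq\omega_{v_0}/8$. On the other hand, \eqref{weil} and \eqref{line} give $\eta(u)\ll B_1/p$. These are incompatible when $p$ is large.
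\end{proof}

\subsection{Proof of Proposition \ref{finite}}

Suppose that the proposition fails. Applying $\Theta$, we obtain a sequence of distinct points of $\Lambda$ of bounded height, and we may take it to be sorted. By Lemma \ref{typeC} there is a place $v_0$ of type (U) or (R). In the first case replace $P_i$ by $\Phi_{v_0}(\varphi_{v_0})P_i$, and in the second replace it by $(\sigma_{v_0,i}-1)P_i$.

For large $i$ the new points are distinct and have bounded height. By Lemma \ref{congruence} they lie in $\Lambda\cap A_{v_0}$. Sort the new sequence. Lemmas \ref{typeC}, \ref{typeR} and \ref{typeU} now show that $\sum(\log p_v)/p_v$ converges over the set of all admissible places. This is false. \qed

\section{Points of low degree on curves}

In this last section we prove the theorems of the introduction, and give two examples.

\subsection{Divisor classes}

Let $F$ be $\Kcyc$ or $\Kab$. For $P\in C(\Qbar)$, let $D_P$ be the sum of the conjugates of $P$ over $F$. It is an effective $F$-rational divisor of degree $[F(P):F]$.

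\begin{lemma}\label{classes}
Let $P$ run over the points with $[F(P):F]=e$ and $h(P)\leq B$. Then the classes $[D_P]\in\Pic^e(C)(F)$ lie in finitely many cosets of $J(F)_{\mathrm{tors}}$.
\end{lemma}

\begin{proof}
We may assume that $J\neq0$. Choose a $K$-rational divisor $D_0$ of degree $m>0$. The morphism $C\to J$ given by $Q\mapsto[mQ-D_0]$ sends points of bounded height to points of bounded canonical height. By the triangle inequality, the points $[mD_P-eD_0]\in J(F)$ have bounded canonical height. By Proposition \ref{finite}, they fall into finitely many classes modulo torsion. If $P$ and $P'$ give the same class, then $m[D_P-D_{P'}]$ is torsion, and hence so is $[D_P-D_{P'}]\in J(F)$.
\end{proof}

We will use two standard facts.
\begin{itemize}
\item If two distinct effective $F$-rational divisors of degree $e$ are linearly equivalent, then $\gon_F(C)\leq e$. Indeed, by Hilbert's Theorem 90, their difference is the divisor of a function defined over $F$.
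\item If $f:C\to\PP^1$ is nonconstant, then $h$ is bounded on a set of points exactly when the Weil height is bounded on its image. So if $\gon_F(C)\le d$, the preimages of the roots of unity show that $C$ is not Northcott in degree $d$ over $F$.
\end{itemize}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thmA}]
We have just seen that the condition on the gonality is necessary. Suppose that $\gon_{\Kcyc}(C)>d$, and let $e\leq d$. The group $J(\Kcyc)_{\mathrm{tors}}$ is finite by \cite{Ribet}. By Lemma \ref{classes}, the points of degree $e$ and height at most $B$ give only finitely many classes $[D_P]$. Each of these classes contains only one effective $\Kcyc$-rational divisor. Hence there are finitely many such points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Put $F=\Kab$. Condition (i) implies that $C$ is not Northcott in degree $d$, so we assume throughout that $\gon_F(C)>d$.

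($\Rightarrow$) Suppose that there are infinitely many points of bounded height and of some degree $e\leq d$. Distinct divisors $D_P$ have distinct classes. By Lemma \ref{classes}, there are $\xi_0\in W_e(F)$ and an infinite set $\mathcal T\subseteq J(F)_{\mathrm{tors}}$ with $\xi_0+\mathcal T\subseteq W_e$.

By Raynaud's theorem \cite{Raynaud}, the Zariski closure of $\mathcal T$ over $\Qbar$ is a finite union of translates of abelian subvarieties. Let $t+A'$ be a component of positive dimension, with $t\in\mathcal T$. The $F$-rational torsion points are dense in $A'$, so $A'$ is defined over $F$. Thus (ii) holds with $\xi=\xi_0+t$.

($\Leftarrow$) Suppose that (ii) holds. The fibre of $\Sym^eC\to W_e$ over an $F$-rational point is a Severi--Brauer variety. Since $F$ contains all roots of unity, its Brauer group is trivial \cite[II.3.3]{Serre}, so this fibre is a projective space over $F$. It is a single point, because $\gon_F(C)>e$.

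Hence $W_e(F)$ lies in the open set over which $\Sym^eC\to W_e$ is an isomorphism. The inverse is a morphism on this open set, so it sends sets of bounded height to sets of bounded height. For $b\in A'(F)_{\mathrm{tors}}$, let $E_b$ be the effective $F$-rational divisor in the class $\xi+b$. These are infinitely many divisors of bounded height in $\Sym^eC$. Since $C^e\to\Sym^eC$ is finite, the points in their supports have bounded height. They have degree at most $d$ over $F$, so $C$ is not Northcott in degree $d$.

For the last assertion, note that in this situation $E_b+E_{-b}$ is linearly equivalent to $2E_0$. The two divisors differ for all but finitely many $b$, and so $\gon_F(C)\leq2d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
(i) A reducible fibre contains a point of degree at most $\frac12\deg f<\gon_{\Kcyc}(C)$ over $\Kcyc$. The height of this point is bounded in terms of $B$ and $f$. By Theorem \ref{thmA} there are finitely many such points.

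(ii) Each elliptic curve with its subgroup gives a point of degree at most $d$ on $X_0(N)$, and the height of the $j$-invariant is an ample height on this curve. By \cite{Abr}, the geometric gonality of $X_0(N)$ is at least $\frac7{800}$ times the index of $\Gamma_0(N)$ in $\mathrm{SL}_2(\ZZ)$, and so is at least $7N/800$. Now apply Theorems \ref{thmA} and \ref{thmB}.
\end{proof}

\subsection{Examples}

\begin{example}
For $n\geq3$, the Fermat curve $x^n+y^n=1$ has geometric gonality $n-1$, attained by projecting from a rational point. Over $\QQ^{\mathrm{ab}}$ it is therefore Northcott in degree $n-2$, but not in degree $n-1$. By Theorem \ref{thmC}\textup{(i)}, the polynomial $X^n-(1-t^n)$ is irreducible over $\QQ^{\mathrm{ab}}$ for all but finitely many $t\in\QQ^{\mathrm{ab}}$ of height at most $B$.
\end{example}

\begin{example}
Let $K=\QQ(i)$, and let $C$ be the elliptic curve $y^2=x^3-x$. It is Northcott in degree $1$ over $\Kcyc$. All of its torsion points are defined over $\Kab$, so over that field it falls under case \textup{(ii)} of Theorem \ref{thmB} with $d=1$. Its gonality is $2$, so the last assertion of that theorem needs the strict inequality.
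\end{example}

\subsection{Conclusion}

Theorem \ref{thmA} shows that, on a curve, Northcott's theorem fails over $\Kcyc$ only when there is a map to $\PP^1$ to account for it. The proof sees the points only through their images in an abelian variety. It therefore says nothing about varieties whose Albanese variety is trivial, and it leaves the following problem open.

\begin{center}
\emph{\textbf{Question:} If a projective variety has a Zariski dense set of $\Kcyc$-rational points of bounded height, must it be rationally connected?}
\end{center}

\end{document}
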